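\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\title{The exact triangle of a Dehn twist\\ on an arbitrary closed symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $(M^{2n},\omega)$, $n\geq 1$, be a symplectic manifold which is closed, or else tame at infinity. Let $L\subset M$ be a framed Lagrangian sphere, and $\tau_L$ its Dehn twist. No condition is imposed on $[\omega]$, on $c_1(M)$, or on the holomorphic discs bounded by $L$. Floer cohomology is then understood in the sense of Fukaya, Oh, Ohta and Ono, as a $\Z/2$-graded vector space over the real Novikov field $\Lambda$. It is defined for \emph{branes}: closed, oriented, relatively spin Lagrangian submanifolds equipped with a gauge equivalence class of weak bounding cochains. A brane has a potential $w$, and the branes with given potential are the objects of the Fukaya category $\FF_w$. Symplectic automorphisms act on branes by transport of structure. We prove the following.

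\begin{itheorem}\label{th:main}
The sphere $L$ carries a distinguished brane structure, which $\tau_L$ preserves up to orientation. Let $w_L$ be its potential, and let $Y$ be any brane, with potential $w$. If $w=w_L$, there is an exact triangle
\[
HF(L,Y)\otimes L\xrightarrow{\ \ev\ }Y\longrightarrow\tau_L(Y)\longrightarrow HF(L,Y)\otimes L[1]
\]
in the derived category of $\FF_w$. If $w\neq w_L$, then $\tau_L(Y)\cong Y$.
\end{itheorem}

\begin{icorollary}\label{th:les}
For any two branes $L_0,L_1$ with potential $w_L$, there is a long exact sequence
\[
\cdots\to HF(\tau_L(L_0),L_1)\to HF(L_0,L_1)\to HF(L,L_1)\otimes HF(L_0,L)\to\cdots
\]
in which the map out of the tensor product is the Floer product, after identifying $HF(L_0,L)$ with $HF(\tau_L(L_0),L)$. If $L_0,L_1$ share any other potential, then $HF(\tau_L(L_0),L_1)\cong HF(L_0,L_1)$.
\end{icorollary}

For exact Lagrangian submanifolds of an exact symplectic manifold, the sequence is Seidel's \cite{seidel03}, who singled out exactness as the main limitation of his theorem. The categorical version appears in \cite{seidel08}. Monotone versions were proved by Wehrheim and Woodward \cite{ww}, Biran and Cornea \cite{bc}, and Mak and Wu \cite{mw}. Oh \cite{oh} obtained the long exact sequence for branes with zero Maslov class in closed Calabi--Yau manifolds. The general case is mentioned in \cite{mw} as work in progress, and I know of no proof in the literature.

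Two things stand in the way of a direct extension. Seidel's argument rests on the vanishing of a count of sections of a Lefschetz fibration, and curves of negative index can contribute to the analogous count in general. Approaches through surgery (compare \cite{pw}) naturally produce \emph{some} bounding cochain on $\tau_L(Y)$, which then has to be compared with the transported one. We deal with both points by doing Floer theory in the total space of a Lefschetz fibration, with perturbations chosen so that bounding cochains can be restricted to the fibres. Restriction along a path is precisely transport of structure. The thimble is contractible, hence weakly unobstructed in a unique way, and this takes the place of the vanishing theorem.

Several ingredients are borrowed. Deriving the triangle from Lagrangian submanifolds fibred over curves is an idea found, in the exact and monotone settings, in \cite{seidel08,bc} and in unpublished work of Abouzaid and Ganatra. The restriction of bounding cochains to the ends of a cobordism was considered by Hicks \cite{hicks}. The local model, the count of small triangles, and the use of low energy terms to prove acyclicity come from \cite{seidel03}. Some comments on the statement:

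(i) For even $n$, the sphere has only one weak bounding cochain up to gauge equivalence. For odd $n$ there is a one-parameter family of them \cite{st}, and ours is the one that extends over the thimble. It is zero in the monotone case (Remark \ref{re:monotone}).

(ii) Relative spin structures refer to a fixed background bundle on $M$, which we take to be trivialized near $L$. Such a trivialization exists unless $n=2$ and the background class is nonzero on $L$. In that case $\tau_L$ changes the background class, so it does not act on the category at all. Readers content with spin Lagrangians can take the bundle to be trivial.

(iii) The foundations of Floer theory are quoted, in the form set out in Section \ref{sec:review}. At one point, Proposition \ref{th:vertical}, we make a special choice inside their construction. These foundations require characteristic zero, so the $\Z/2$-coefficient statement of \cite{seidel03} is not recovered. The triangle is constructed for each $Y$ separately, and naturality in $Y$ is not addressed.

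(iv) If $HF(L,L)=0$, for instance because $L$ is displaceable, the theorem says that $\tau_L$ fixes every brane up to isomorphism.

The first chapter contains the elementary geometry. The second relates Floer theory in the total space to that in the fibres, and constructs the brane structure on $L$. The third proves the theorem.

\numberwithin{equation}{section}

\section{A fibration built around the twist}

This chapter constructs a Lefschetz fibration with fibre $M$, and three kinds of Lagrangian submanifolds in its total space. Our conventions are those of \cite{seidel03}. In particular, if one starts at the output corner of a polygon contributing to $CF(K',K'')\otimes CF(K,K')\to CF(K,K'')$ and goes counterclockwise, the sides lie on $K,K',K''$ in that order.

\subsection{The local model}

Write $T(\lambda)\subset T^*S^n$ for the disc bundle of radius $\lambda$. Choose a representative $f:S^n\to L$ of the framing, and extend it to a symplectic embedding $\iota:T(2\lambda)\to M$. We usually suppress $\iota$, and denote the fibre of $T(2\lambda)$ at $x\in L$ by $F_x$.

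For each $0<r<1/4$, Seidel constructs a Lefschetz fibration over $\{|z|\leq 1/4\}$, with fibre $T(\lambda)$ and with a closed two-form $\Omega$ on its total space \cite[Lemmas 1.10 and 1.12, Section 3.3]{seidel03}. The formulae defining it are $O(n+1)$-equivariant. It has the following properties.

\begin{itemize}
\item[(M1)] There is one critical point, lying over $0$. Near it, the projection is $\sum x_k^2$ and $\Omega$ is the standard form on $\C^{n+1}$. The fibration is trivial near the boundary of the fibres and flat over $|z|\geq r$, and $\Omega$ is nonnegative on horizontal planes. The counterclockwise monodromy is a model Dehn twist $\tau$, which restricts to the antipodal map on the zero-section.

\item[(M2)] The regular fibres contain Lagrangian spheres which are preserved by parallel transport. They agree with the zero-section over the flat region, and with $\sqrt z\,S^n$ near the critical point.

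\item[(M3)] If $x\neq x'$ and $r$ is sufficiently small, $\tau(F_x)$ meets $F_{x'}$ transversally in exactly one point \cite[Lemmas 1.9 and 1.12(iv)]{seidel03}.

\item[(M4)] In that situation, attach Weinstein handles to $T(2\lambda)$ along $\partial F_x$ and $\partial F_{x'}$, so that the two fibres close up to disjoint exact Lagrangian spheres $L_0',L_1'$. Consider holomorphic triangles with sides on $\tau(L_0'),L,L_1'$, for a regular domain-dependent compatible almost complex structure which is convex near the boundary and independent of the domain near the vertices. They all have the same area, which is at most $\pi r/2$, and the number of isolated ones is odd \cite[Lemma 3.2(ii) and Proposition 3.4]{seidel03}.
\end{itemize}

We extend $\tau$ by the identity to $M$. Up to Hamiltonian isotopy supported near $L$, the result is $\tau_L$, whatever the choices \cite[Section 1.2]{seidel03}. We also glue in a trivial piece to make the model into a fibration with fibre $M$. Neither step requires $M$ to be exact.

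\subsection{Two circles and a segment}\label{sec:fibration}

Let $S=\C\setminus\{-1+i,\,-i\}$. Place copies of the model over the discs of radius $1/4$ around $0$ and $3i$. Over the rest of $S$ take the flat $M$-bundle whose counterclockwise monodromy is $\tau$ around each of the two discs, and $\tau^{-1}$ around each of the two punctures. These pieces fit together to a Lefschetz fibration $\pi:E\to S$ with a closed two-form $\Omega$. Over the flat region, each fibre is identified with $M$ up to powers of $\tau$.

The manifold $E$ contains a trivial piece $S\times(M\setminus T(\lambda))$. For $k=1,2$, let $U_k\subset E$ be the complement of $S\times(M\setminus T(k\lambda))$. The background bundle descends to $M/T(\lambda)$, and so pulls back to $E$.

Let $\beta$ be a positive area form on $S$, cylindrical on the ends. By (M1), $\Omega+\pi^*\beta$ is symplectic, however small $\beta$ may be. Fix a compatible almost complex structure $J_M$ on $M$, tame if $M$ is not closed. On $E$ we only use compatible almost complex structures $J$ which
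\begin{itemize}
\item preserve the horizontal planes and make $\pi$ holomorphic;
\item are standard near the critical points, and translation-invariant over the ends of $S$;
\item equal $i\times J_M$ outside $U_1$.
\end{itemize}
They exist because the space of fibrewise compatible structures is contractible. With any of them, $E$ is tame at infinity.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\begin{scope}
\clip (0,1) circle (1.414);
\fill[black!10] (0,-1) circle (1.414);
\end{scope}
\fill[black!25] (1,0) arc (-45:90:1.414) -- (0,0.414) arc (90:45:1.414);
\draw (0,1) circle (1.414);
\draw (0,-1) circle (1.414);
\draw[thick] (0,0)--(0,3);
\node at (0,0) {$\times$}; \node at (0,3) {$\times$};
\draw (-1,1) circle (0.05); \draw (0,-1) circle (0.05);
\node at (-0.45,0) {$B$}; \node at (0.7,1.2) {$\Delta$};
\node at (1.3,0) {$1$}; \node at (-1.45,0) {$-1$};
\node at (-0.25,0.62) {$p_1$}; \node at (0.3,2.6) {$p_0$};
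\node at (-0.2,1.6) {$\sigma$};
\node at (1.75,1.5) {$\gamma_0$}; \node at (1.75,-1.5) {$\gamma_1$};
\end{tikzpicture}
\caption{The base. Crosses are critical values, and small circles are punctures.}
\end{figure}

Consider the curves
\[
\gamma_0=\{|z-i|=\sqrt2\},\qquad \sigma=[0,3i],\qquad \gamma_1=\{|z+i|=\sqrt2\}.
\]
The circles meet at $\pm1$ and bound a bigon $B$ containing $0$, whose lower side lies on $\gamma_0$. The segment crosses $\gamma_k$ at a point $p_k$. Let $\Delta$ be the triangle with vertices $1,p_0,p_1$ shown in the figure, and put $P=B\cup\Delta$. Each of the three curves meets $P$ in an arc. Choose slightly longer closed arcs $I_0,I_\sigma,I_1$ on them; $I_\sigma$ starts at $0$ and ends just beyond $p_0$.

Each circle encloses one critical value and one puncture, so the monodromy around it is trivial. Identify $E_{-1}$ with $M$. For Lagrangian submanifolds $N,X\subset M$, parallel transport gives Lagrangian submanifolds of $E$,
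\[
K_N\cong\gamma_0\times N,\qquad K_X\cong\gamma_1\times X.
\]
(The letter $N$ will always go with $\gamma_0$, and $X$ with $\gamma_1$.) The spheres from (M2) over $\sigma$, together with the two critical points, form a Lagrangian homotopy sphere $\Theta$. Its part over $I_\sigma$ is a ball, the \emph{thimble}. We give $K_N$ and $K_X$ product relative spin structures, and $\Theta$ its unique spin structure. This also fixes the spin structure of $L$.

Trivialize the fibration along $I_0$ by parallel transport from $-1$, and extend this to a flat trivialization over $\Delta$. Since the monodromy around $\partial B$ is $\tau$, we have
\begin{equation}\label{eq:fibres}
\begin{array}{ll}
(K_N,K_X)=(N,X)&\text{over }-1,\\[2pt]
(K_N,\Theta,K_X)=(N,L,\tau^{-1}(X))&\text{over the sides of }\Delta.
\end{array}
\end{equation}
Orient $\gamma_0$, and then orient $\sigma$ and $\gamma_1$ so that $p_0$ and $p_1$ have even degree, as Floer generators in $S$ for $(\gamma_0,\sigma)$ and $(\sigma,\gamma_1)$. The rigid triangle $\Delta$ shows that $1$ has even degree for $(\gamma_0,\gamma_1)$, and the bigon shows that $-1$ has odd degree.

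\subsection{Polygons in the base}

Call a possibly nodal polygon in $S$ \emph{directed} if its boundary, read counterclockwise from the output, runs along $\gamma_0,\sigma,\gamma_1$ in that order. Some of the curves may be omitted, but none is visited twice. A point where the boundary changes curve is called a \emph{switch}. We use the same words for polygons in $E$ with sides on the submanifolds above. The components of a directed polygon are directed.

\begin{lemma}\label{th:base}
A directed holomorphic polygon in $S$ is constant if it has no switches, or two switches at the same point of $S$. Any other one lies in $P$ and is of one of these types:
\begin{itemize}
\item sides $\gamma_0,\gamma_1$, input $1$, output $-1$, with degrees $(1,0)$ over $(B,\Delta)$;
\item sides $\gamma_0,\sigma,\gamma_1$, output $1$, with degrees $(0,1)$;
\item sides $\gamma_0,\sigma,\gamma_1$, output $-1$, with degrees $(1,1)$.
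\end{itemize}
\end{lemma}

\begin{proof}
By the argument principle, the number of preimages of a point off the curves is the winding number of the boundary around it. The three complementary regions outside $P$ each contain a puncture or are unbounded, so the number is zero there. By the open mapping theorem, every nonconstant component lies in $P$. The polygon is connected, so it is either constant or contained in $P$.

In the second case each side stays in an arc. The winding numbers over $B$ and $\Delta$ are therefore determined by the switches. They are nonnegative, and both vanish only for a constant map. A strip with input $-1$ and output $1$ would have winding number $-1$ over $B$. The remaining possibilities are those listed.
\end{proof}

We say that a directed polygon in $E$ is \emph{of fibre type} if it has no switches, or two switches over the same point. By the lemma, a holomorphic polygon of fibre type lies in one fibre. Its components are again of fibre type.

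\section{Floer theory, fibre by fibre}

\subsection{What is taken from the literature}\label{sec:review}

Let $\Lambda_0\subset\Lambda$ be the Novikov ring, with formal variable $T$ and maximal ideal $\Lambda_+$. Take a closed or tame symplectic manifold, and a finite collection of closed, oriented, relatively spin Lagrangian submanifolds which intersect cleanly. We use the following results. They are developed in \cite{fooo09,fooo20,fooo1,fooo2} for one submanifold, and in \cite[Sections 3 and 12--15]{fukaya25} and \cite{afooo} for collections. Tame manifolds are explicitly admitted in \cite{fooo1,fooo2,fukaya21}.

\begin{itemize}
\item[(F1)] An \emph{admissible choice} of almost complex structure and virtual perturbations defines a curved, strictly unital, gapped filtered $A_\infty$-category over $\Lambda_0$. The space $CF(N,N')$ consists of differential forms on $N\cap N'$, twisted by orientation lines. The operations $\m_k$ count stable holomorphic polygons, with weight $T^{\mathrm{area}}$. Modulo $\Lambda_+$, $CF(N,N)$ is the de Rham algebra of $N$. A weak bounding cochain with potential $w$ is an odd element $b\in CF(N,N)$, with coefficients in $\Lambda_+$, such that $\sum_k\m_k(b,\dots,b)=w\cdot1$. Inserting such cochains and passing to $\Lambda$ gives the uncurved category $\FF_w$ of the collection.

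\item[(F2)] Any two admissible choices can be joined by a one-parameter family. A family defines a \emph{pseudo-isotopy}, which is an $A_\infty$-structure on forms over $[0,1]\times(N\cap N')$ restricting to the given ones at the ends. Declare two weak bounding cochains to correspond if they are the restrictions of one on $[0,1]\times N$. This is a bijection on gauge equivalence classes, it is independent of the family, and it extends to a quasi-equivalence of the categories $\FF_w$. A subcollection gives a full subcategory.

\item[(F3)] A brane and its image under a Hamiltonian isotopy are isomorphic objects of $\FF_w$, for any clean collection containing both.
\end{itemize}

(Some of the sources write out only the case $w=0$. Because the unit is strict, the terms $w\cdot1$ cancel in pairs, and the arguments are the same for all $w$.) It is through (F2) that branes, and the action of symplectic automorphisms on them, are defined. Theorem \ref{th:main} is a statement about twisted complexes over a finite clean collection containing Hamiltonian isotopic copies of $L$, $Y$ and $\tau_L(Y)$. By (F2) and (F3), it does not matter which collection is used.

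We also need to recall how an admissible choice is made. There are three steps.

\begin{itemize}
\item[(A)] For each stable holomorphic polygon $p$, and each nearby smooth polygon $u$, one specifies a finite-dimensional space $\Ob_p(u)$ of $(0,1)$-forms with values in the pullback tangent bundle. The Kuranishi chart at $p$ is $\{u:\bar\partial u\in\Ob_p(u)\}$. Any system of such spaces which satisfies \cite[Definition 5.1]{fooo1}, is componentwise in the sense of \cite{fooo2}, and does not depend on the inputs other than corners, may be used.

To construct one, choose spaces $\Ob_q$ at finitely many polygons $q$ in each moduli space. They must be large enough to make the linearized operator onto, and the output evaluation submersive. Carry them to nearby maps by parallel transport. Then $\Ob_p(u)$ is the sum of those for which $q$ is close to $p$, or to a union of components of $p$; a small perturbation makes the sum direct. The neighbourhoods involved can be taken as small as one likes.

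\item[(B)] Given $a>0$, the operations modulo $T^a$ are defined by pulling back and pushing forward forms along the evaluation maps. For this one perturbs the Kuranishi sections by continuous families of multisections, so that the output evaluation is submersive on the zero sets. In the process, the charts are replaced by ones obtained from them by taking open subsets, fibre products and collars.

\item[(C)] The structures for increasing $a$ are joined by pseudo-isotopies, built from the same Kuranishi charts. Starting with any one of them, these are used to extend it to all orders. Each new operation is a sum of iterated integrals of compositions of the previous ones \cite[Chapters 21--22]{fooo20}.
\end{itemize}

Two consequences will be used. First, (A) and (B) proceed by induction over components. Choices made for a class of polygons closed under taking components can therefore be extended to all polygons. Second, modulo the $T^a$ with which (C) starts, an empty moduli space contributes zero, and a compact moduli space of smooth, regular, isolated polygons contributes its signed number of points.

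We record some standard obstruction theory, compare \cite[Section 3.6]{fooo09}.

\begin{lemma}\label{th:mc}
Let $A$ be a curved, strictly unital, gapped $A_\infty$-algebra, which modulo $\Lambda_+$ is the de Rham algebra of a compact connected manifold $Q$, possibly with corners.
\begin{enumerate}
\item[(i)] If $Q$ is contractible, $A$ has a weak bounding cochain. If $H^{odd}(Q;\R)=0$, it has at most one up to gauge equivalence.
\item[(ii)] Let $Q'\subset Q$ be a compact submanifold whose inclusion is a homotopy equivalence. Suppose that restriction of forms is a strict homomorphism $A\to A'$. Then every weak bounding cochain in $A'$ lifts to one in $A$ with the same potential.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the energy. For any odd $b$ and any $w$, the error $\sum\m_k(b,\dots,b)-w\cdot1$ is killed by the $b$-deformed differential. Its leading term is therefore a closed even form. If $Q$ is contractible, that form is a constant plus an exact form, and it can be removed by changing $w$ and $b$. In (ii), start with any lift. The leading term of the error lies in the acyclic complex of forms vanishing on $Q'$, so it can be removed without changing $w$ or the restriction of $b$.

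For uniqueness, compare two solutions at the lowest order where they or their potentials differ. Since $1$ is not exact, the potentials agree at that order, and the difference of the cochains is a closed odd form. It is then exact, and a gauge transformation removes it.
\end{proof}

\subsection{Vertical perturbations}

Let $\NN$ be a finite set of Lagrangian submanifolds of $M$, and $X$ one more. Suppose that $\Theta$, $K_X$ and the $K_N$, $N\in\NN$, intersect cleanly, and transversally whenever they lie over different curves. We are only interested in the directed subcategory of their curved Fukaya category. It consists of the spaces $CF(K,K')$ for which the curve under $K$ does not come after that under $K'$, in the order $\gamma_0,\sigma,\gamma_1$. Its operations count directed polygons.

\begin{prop}\label{th:vertical}
For any $J$ as in Section \ref{sec:fibration}, there is an admissible choice on $E$ with the following properties.
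\begin{enumerate}
\item[(i)] The forms which vanish over the arcs $I_0,I_\sigma,I_1$ make up an ideal in the directed subcategory. We denote the quotient by $\CC$.
\item[(ii)] Let $z$ be a point on one of the arcs, with $|z|\geq1/4$. There is an admissible choice for the Lagrangian submanifolds which our collection cuts out in $E_z$, such that restriction of forms to $E_z$ intertwines the operations of fibre type with the operations in $E_z$. If $z$ is a crossing point, the generators over it are shifted by its degree.
\item[(iii)] Over any subinterval of an arc which lies in $|z|\geq1/4$, restriction yields a pseudo-isotopy between the choices at the endpoints. Here the fibres are identified by parallel transport.
\item[(iv)] No operation takes an input in $CF(K_N,K_X)$ lying over $-1$ to an output lying over $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q$ be a stable holomorphic polygon of fibre type, with underlying map $u$ into a regular fibre $E_z$. Write $TE^v=\ker D\pi$. Since $\pi$ is holomorphic, the linearized operator at $q$ preserves the first term of the sequence
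\[
0\longrightarrow u^*TE^v\longrightarrow u^*TE\longrightarrow T_zS\longrightarrow0.
\]
On that term it is the linearized operator of $q$ as a polygon in $E_z$. On the quotient it induces the standard $\bar\partial$-operator on a trivial line bundle, which we call the horizontal operator.

If there are no switches, the horizontal boundary condition is the constant line $T_z\gamma$, where $\gamma$ is the relevant curve. The horizontal operator is then onto, with kernel $T_z\gamma$. If there are two switches, the components joining them are strips with constant transverse boundary conditions, on which the operator is invertible. On every other disc or sphere component it is onto with kernel the constants, and those are fixed by the matching conditions at the nodes. So in this case the horizontal operator is invertible.

It follows that if a space of $TE^v$-valued forms satisfies the requirements of (A) for $q$ in $E_z$, it also does so for $q$ in $E$. Choose $\Ob_q$ in this way whenever $q$ is of fibre type and $z$ is at distance at least $1/8$ from the critical values. Transport these spaces by a connection which preserves $TE^v$ and $J$, and perturb them only among $TE^v$-valued forms. For other $q$, choose $\Ob_q$ arbitrarily. The components of a polygon of fibre type are of fibre type and lie in the same fibre. Hence, if the neighbourhoods in (A) are small, $\Ob_p(u)$ consists of $TE^v$-valued forms for all $p$ of fibre type at distance at least $1/6$ from the critical values.

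Let $u$ be a point in the chart at such a $p$. Then $\bar\partial(\pi\circ u)=D\pi(\bar\partial u)=0$, so $\pi\circ u$ is constant by Lemma \ref{th:base}. Thus the whole chart consists of maps into fibres. With two switches, it is exactly the chart for the fibre $E_z$ defined by the same spaces $\Ob_p$. Without switches, it comes with a submersion to $\gamma$, every evaluation map covers that submersion, and the fibre over $z\in\gamma$ is the chart for $E_z$. In other words, it is a chart for the one-parameter family of moduli spaces in the fibres. The conditions in (A) are inherited by the restrictions to each fibre. Passing to open subsets, fibre products and collars preserves this description.

Now carry out (B) in $E$, in any way. Consider polygons without switches, in the region just discussed. The output evaluation is submersive on the perturbed zero sets, and so is its composition with $\pi$. The perturbations therefore restrict to perturbations as in (B) for each fibre, and to a one-parameter family of them over each interval. Because all evaluation maps cover the same map to $\gamma$, and integration along the fibre commutes with base change, restriction of forms intertwines the operations. For polygons with two switches, the charts and perturbations already live in one fibre. In each fibre we have obtained choices for the directed polygons, and we extend them to an admissible choice.

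The signs agree as well. The determinant line of the linearized operator is the product of the vertical and horizontal ones, and the relative spin structures are products over the intervals. Without switches, the horizontal factor is $T_z\gamma$, which cancels against the same factor in the target of the output evaluation. So the relative orientation used in pushing forward is that of the fibre. With two switches the horizontal factor is trivial, and each of the two orientation lines is tensored with that of the crossing point. This is the shift in (ii). We have proved (ii) and (iii) modulo $T^a$.

For (i), the same description shows that on charts without switches, away from the critical values, the output over an arc depends only on the inputs over that arc. On the remaining charts without switches, once they are small, all evaluation maps land over the disc of radius $1/4$ around one critical value. The first disc meets $\sigma$ inside $I_\sigma$, and the second is disjoint from $I_\sigma$. Polygons with switches lie over $P$, so on small charts around them all evaluation maps land over the arcs. Property (iv) holds because the moduli spaces are empty, by Lemma \ref{th:base}.

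Everything said so far applies to the pseudo-isotopies in (C), which use the same charts. The formulae for the extension involve only compositions and integration in the auxiliary parameter. They therefore preserve ideals and property (iv), and they commute with restriction. On each fibre or interval they reduce to step (C) for the restricted data. This proves the statement to all orders.
\end{proof}

The proof is unchanged if $E$ and $J$ depend on an additional parameter. For polygons of fibre type it simply adds a trivial summand to the kernel of the horizontal operator.

\subsection{The brane structure on the sphere}

The algebra $\CC(\Theta,\Theta)$ is a deformation of the de Rham algebra of the thimble. By Lemma \ref{th:mc}(i) it has a weak bounding cochain $b_\Theta$, unique up to gauge equivalence. Restrict it to the fibre over $p_0$, identified with $M$ as in \eqref{eq:fibres}. By Proposition \ref{th:vertical}(ii), the result is a weak bounding cochain $b_L$ on $L$. We denote its potential by $w_L$.

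\begin{prop}\label{th:sphere}
The brane $(L,b_L)$ depends only on the framed sphere and its orientation. It is preserved by $\tau$, except that the orientation is reversed for even $n$.
\end{prop}

\begin{proof}
For even $n$ this follows from the uniqueness in Lemma \ref{th:mc}(i). The following argument covers all $n$.

Only discs with boundary on $\Theta$ enter into the definition, so $\NN$ and $X$ play no role. Composing $\iota$ with an element of $O(n+1)$ does not change the fibration, by equivariance. Up to that operation, any two sets of geometric choices ($\iota$, $\lambda$, $r$, the cutoff functions in the model, $\beta$ and $J$) can be joined by a smooth path, along which $\lambda$ may have to become small. Along the path, all discs lie in fibres. The part of $E$ over $I_\sigma$ is, up to homotopy, $M$ with the thimble attached along $L$. Hence the areas of the discs are the areas of the corresponding classes in $H_2(M,L)$, and do not vary with the parameter.

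Apply the parametrized form of Proposition \ref{th:vertical}, extending the given perturbations at the two ends. This yields an $A_\infty$-structure on forms over the product of $[0,1]$ with the thimble. It restricts to the two given structures, and over $p_0$ to a pseudo-isotopy on $[0,1]\times L$. The product is contractible, so it carries a weak bounding cochain. At the two ends, that cochain is gauge equivalent to the respective $b_\Theta$. Its restriction to $[0,1]\times L$ shows that the two cochains $b_L$ correspond in the sense of (F2).

Finally, $\tau$ carries the construction based on $\iota$ to that based on $\tau\circ\iota$. The latter embedding extends the composition of $f$ with the antipodal map, which represents the same framing. So the second assertion follows from the first.
\end{proof}

\begin{remark}\label{re:monotone}
Suppose that on $H_2(M,L)$ the area is a positive multiple of the Maslov index. For degree reasons, $\m_0$ is then a function on the thimble. The relation $\m_1(\m_0)=0$ says that this function is constant. Hence one can take $b_\Theta=0$, and $b_L=0$.
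\end{remark}

\section{Assembling the triangle}

We show that the product $CF(\Theta,K_X)\otimes CF(K_N,\Theta)\to CF(K_N,K_X)$ is a quasi-isomorphism, by computing it at low energy. The theorem is what this says in terms of the fibres.

\subsection{Preliminaries}

Fix the brane $Y$, with potential $w$. Let $X$ be a Hamiltonian perturbation of the brane $\tau_L(Y)$. Let $\NN$ consist of Hamiltonian perturbations $N_1$ of $Y$ and $N_2$ of $X$, and also, if $w=w_L$, a Hamiltonian perturbation $N_3$ of $(L,b_L)$.

We take the perturbations generic. Then $L$, $X$ and the $N_k$ are pairwise transverse and have no triple points, and no point of $N_k\cap L$ is antipodal to a point of $X\cap L$. Choose $\lambda$ and $\iota$ so that $X$ and the $N_k$ meet $T(2\lambda)$ in unions of fibres $F_x$. These fibres are all distinct. Choose $J_M$.

\begin{lemma}\label{th:thin}
There is an $\hbar>0$, independent of $r$, $\beta$ and $J$, with the following property. Let $N\in\NN$. A stable directed polygon in $E$ with sides on $K_N,\Theta,K_X$ and area less than $\hbar$ either lies in the interior of $U_2$, or lies in $S\times\{x\}$ for some $x\in M\setminus T(\lambda)$.
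\end{lemma}

\begin{proof}
Outside $U_1$, the projection to $M$ is holomorphic and does not increase area. Suppose that the polygon meets $U_1$ and does not lie in the interior of $U_2$. Its projection then crosses the shell $T(2\lambda)\setminus T(\lambda)$. There it is a proper $J_M$-holomorphic curve with boundary on a fixed disjoint union of cotangent fibres. A nonconstant component passes through the middle part of the shell, so the monotonicity lemma \cite{sikorav} gives a lower bound on its area.

Suppose instead that the polygon avoids $U_1$. It then projects to a union of $J_M$-holomorphic spheres, discs and strips in $M$, with boundary on $N$ and $X$. By Gromov compactness, the areas of the nonconstant ones have a positive lower bound. Take $\hbar$ below both bounds.
\end{proof}

Now choose $r<\hbar/4$, small enough for (M3) to hold for all $x\in N_k\cap L$ and $x'\in X\cap L$. Choose $\beta$ with $\int_P\beta<\hbar/2$. Let $\tau$ be the resulting twist, and put
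\[
Y'=\tau^{-1}(X).
\]
As a brane, $Y'$ is Hamiltonian isotopic to $Y$. The points $x'\in L\cap X$ correspond to the points $\tau^{-1}(x')\in L\cap Y'$. For $N\in\NN$, the intersection $N\cap Y'$ is transverse and consists of
\begin{itemize}
\item the \emph{old} points, those of $N\cap X$, which lie outside $T(2\lambda)$;
\item one \emph{new} point $p(x,x')\in F_x\cap\tau^{-1}(F_{x'})$ for each $x\in N\cap L$ and $x'\in L\cap X$, which lies in $T(\lambda)$.
\end{itemize}
In particular, our collection in $E$ satisfies the assumptions of Proposition \ref{th:vertical}.

\subsection{Polygons of low energy}

Start with a $J$ which, in the trivialization \eqref{eq:fibres}, is independent of the base point over $\Delta$. It will be perturbed slightly in the next proof. In this section, polygons have no marked points other than their corners.

\begin{lemma}\label{th:triangles}
One can choose $J$ so that the following holds for all $N\in\NN$, $x\in N\cap L$ and $x'\in L\cap X$. Consider the stable triangles with sides on $K_N,\Theta,K_X$, inputs $x$ and $\tau^{-1}(x')$, and area less than $\hbar$. They all have output $p(x,x')$ over $1$, and they all have the same area. They are smooth and regular, they form a compact space, and the number of isolated ones is odd.
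\end{lemma}

\begin{proof}
The inputs lie in $U_1$, so by Lemma \ref{th:thin} the triangles lie in $U_2$. The output cannot lie over $-1$, since $N\cap X$ is outside $T(2\lambda)$. By Lemma \ref{th:base}, the projection has degree one over $\Delta$ and zero over $B$. So one component is a section over $\Delta$, and all others lie in fibres.

The sides are connected, hence lie on $F_x$, $L$ and $\tau^{-1}(F_{x'})$. This forces the output to be $p(x,x')$. These three submanifolds of $T(2\lambda)$ are exact, and any two of them meet in a single point. Components in fibres therefore have zero area, and by stability there are none.

Our triangles are thus maps $\Delta\to T(2\lambda)$ with the given boundary conditions, and by Gromov compactness they form a compact space. They are nonconstant, since $x$ and $x'$ are not antipodal. Each has a vertex on $L$, so it has nonzero derivative at some interior point which maps into the interior of $T(\lambda)$. By compactness, such points can be found within a fixed open set $O$ whose closure lies in the interior of $\Delta$. A small generic perturbation of the vertical part of $J$ over $O\times T(\lambda)$ then makes all these maps regular, by the usual argument \cite[Section 2.2]{seidel03}. Lemma \ref{th:thin} and the preceding discussion still apply to the perturbed $J$. The triangles are also regular in $E$, because $\Delta$ is a rigid regular triangle in $S$.

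Apply $\tau$, so that the boundary conditions become $\tau(F_x),L,F_{x'}$, and embed $T(2\lambda)$ in the manifold from (M4). Triangles in that manifold have area at most $\pi r/2<\hbar$. The estimate in the shell confines them to $T(2\lambda)$. Their area in $E$ is at most $\pi r/2+\int_\Delta\beta<\hbar$. So they are precisely the triangles under consideration, and (M4) finishes the proof.
\end{proof}

\begin{lemma}\label{th:strips}
Let $x$ be an old point over $1$. The only nonconstant stable strip with sides on $K_N,K_X$, input $x$ and area less than $\hbar$ is $B\times\{x\}$. It is regular and isolated, and its output is $x$ over $-1$.
\end{lemma}

\begin{proof}
The input is outside $U_2$, so by Lemma \ref{th:thin} the strip lies in $S\times\{x\}$. Lemma \ref{th:base} identifies it with $B\times\{x\}$, which has area less than $\hbar$. The linearized operator is a direct sum. One summand belongs to the bigon $B$, and is onto with kernel given by translation. The other belongs to the constant strip at the transverse intersection point $x$, and is invertible.
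\end{proof}

\subsection{An acyclic complex}

Fix $J$ as in Lemma \ref{th:triangles}. Make an admissible choice as in Proposition \ref{th:vertical}, starting step (C) at some $a>\hbar$. Represent the branes $N_k$ and $X$ by weak bounding cochains in the fibre $E_{-1}$. Lift those to $\CC(K_{N_k},K_{N_k})$ and $\CC(K_X,K_X)$ by Lemma \ref{th:mc}(ii). Equip $\Theta$ with $b_\Theta$. From now on all operations are deformed by these cochains, and the coefficients are $\Lambda$.

The objects $K_N$ form an uncurved $A_\infty$-category $\BB$, and $\MM=\CC(-,K_X)$ is a module over it. So is
\[
\MM'=\CC(\Theta,K_X)\otimes\CC(-,\Theta).
\]
Indeed, the differentials on the two factors square to the scalars $\pm(w-w_L)$, with opposite signs, and these cancel. The operations with one input in each factor, and any number in $\BB$, define a module homomorphism
\[
\phi:\MM'\longrightarrow\MM.
\]
This is the usual evaluation homomorphism. The curvature of $\Theta$ does not affect the equations for it, because $\m_k$ vanishes on the unit for $k\geq3$.

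\begin{prop}\label{th:acyclic}
The homomorphism $\phi$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Fix $N\in\NN$, and let $(D,d)$ be the mapping cone of $\phi$ at $K_N$. As a vector space,
\[
D=C'\oplus C^{new}\oplus C^{old}\oplus C''.
\]
Here $C'=\MM'(K_N)$ has a basis of pairs $(x,x')$. The summands $C^{new}$ and $C^{old}$ are spanned by the new and old points over $1$, and $C''$ by the points of $N\cap X$ over $-1$. Consider the block of $d$ which maps
\[
C'\oplus C^{old}\longrightarrow C^{new}\oplus C''.
\]
Match up the bases by $(x,x')\mapsto p(x,x')$ and $x\mapsto x$. The block is then a square matrix of size $\frac12\dim D$, with entries in $\Lambda_0$.

A polygon with insertions of bounding cochains gives a polygon of the same area without them, by forgetting those marked points. Lemmas \ref{th:triangles} and \ref{th:strips} therefore show that every off-diagonal entry is divisible by $T^\hbar$. They also show that each diagonal entry has the form $T^\alpha(\nu+\epsilon)$, where $\alpha<\hbar$, $\nu$ is an odd integer, and $\epsilon\in\Lambda_+$. The term $\epsilon$ collects the polygons of area at least $\hbar$, and those with insertions; the latter contribute to $\Lambda_+$ because the bounding cochains have coefficients there.

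In the expansion of the determinant, the product of the diagonal entries thus has strictly smaller valuation than every other term. So the determinant is nonzero, and $d$ has rank at least $\frac12\dim D$. Since $d^2=0$, the complex is acyclic.
\end{proof}

\subsection{Back to the fibre}

For $z\in I_0$, restriction to $E_z$ is a strict functor $\rho_z$ from $\BB$ to the category $\FF_w$ of the collection $\NN$ in that fibre. It is a quasi-equivalence. Indeed, on each morphism space it is onto, and its kernel is acyclic modulo $\Lambda_+$, hence acyclic. By Proposition \ref{th:vertical}(iii) and (F2), $\rho_z(K_N)$ is the brane $N$ for every $z$.

By Proposition \ref{th:vertical}(iv), the generators over $-1$ span a submodule $\MM_-\subset\MM$. Let $\MM_+$ be the quotient. Proposition \ref{th:vertical}(ii) and \eqref{eq:fibres} give
\begin{equation}\label{eq:modules}
\begin{gathered}
\MM_+=\rho_1^*\,CF(-,Y'),\qquad \MM_-=\rho_{-1}^*\,CF(-,X)[-1],\\
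\CC(-,\Theta)=\rho_{p_0}^*\,CF(-,L),\qquad \CC(\Theta,K_X)=CF(L,Y').
\end{gathered}
\end{equation}
It is essential that these identities hold with the correct bounding cochains. The cochain on $K_X$ restricts to that of $X$ over $-1$. By Proposition \ref{th:vertical}(iii), its restrictions over $p_1$ and $1$ represent the same brane in the trivialization along $\gamma_1$. In the trivialization \eqref{eq:fibres} they therefore represent $\tau^{-1}(X)=Y'$, with the transported brane structure. Similarly, $b_\Theta$ restricts to the brane $(L,b_L)$ over both $p_0$ and $p_1$.

By (F3), $Y'$ is isomorphic to $N_1$ in the fibre over $1$, and $X$ is isomorphic to $N_2$ in the fibre over $-1$. Since the $\rho_z$ are quasi-equivalences, $\MM_+$ and $\MM_-[1]$ are quasi-isomorphic to the Yoneda modules of $K_{N_1}$ and $K_{N_2}$.

Suppose first that $w\neq w_L$. Let $d_1$ be the differential on the first factor of $\MM'$. Its anticommutator with the total differential is $2d_1^2=\pm2(w-w_L)$, which is invertible. So $\MM'$ is acyclic, and by Proposition \ref{th:acyclic} so is $\MM$. The connecting homomorphism $\MM_+\to\MM_-[1]$ is then a quasi-isomorphism. The Yoneda lemma gives $K_{N_1}\cong K_{N_2}$, and applying $\rho_{-1}$ gives $Y\cong\tau_L(Y)$.

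Now suppose that $w=w_L$, and write $V=HF(L,Y)$. As before, $\CC(-,\Theta)$ is represented by $K_{N_3}$, and hence $\MM'$ by $V\otimes K_{N_3}$. By Proposition \ref{th:acyclic}, we may replace $\MM$ by $\MM'$ in the exact triangle
\[
\MM\longrightarrow\MM_+\longrightarrow\MM_-[1]\longrightarrow\MM[1].
\]
All three terms are now represented by twisted complexes over $\BB$, and the Yoneda embedding of those is exact, full and faithful. Applying $\rho_{-1}$ and (F3), we get an exact triangle
\begin{equation}\label{eq:triangle}
V\otimes L\xrightarrow{\ g\ }Y\longrightarrow\tau_L(Y)\longrightarrow V\otimes L[1].
\end{equation}

\subsection{The first map}

It remains to identify $g$. No further holomorphic curves are needed for that.

\begin{lemma}
There is an automorphism $h$ of $V\otimes L$ such that $g=\ev\circ h$.
\end{lemma}

\begin{proof}
The algebra $R=HF(L,L)$ is the cohomology of a deformation of $H^*(S^n;\Lambda)$, so its dimension is $0$ or $2$. In the first case $V=0$, and there is nothing to prove. In the second case, apply $HF(L,-)$ to \eqref{eq:triangle}. The first map becomes a homomorphism of graded $R$-modules $g_*:V\otimes R\to V$, and exactness gives
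\[
\dim HF(L,\tau_L(Y))=(2\dim V-\operatorname{rank}g_*)+(\dim V-\operatorname{rank}g_*).
\]
By Proposition \ref{th:sphere}, the left-hand side is $\dim HF(\tau_L^{-1}(L),Y)=\dim V$. Hence $g_*$ is onto. So is $\ev_*$, because $R$ has a unit.

Graded $R$-modules are the modules over a finite-dimensional algebra. Any surjection from the projective module $V\otimes R$ to $V$ is therefore the direct sum of a projective cover of $V$ and the zero map on a complement. By the Krull--Schmidt theorem, the complements for $g_*$ and $\ev_*$ are isomorphic. Consequently $g_*=\ev_*\circ h_*$ for some graded $R$-linear automorphism $h_*$ of $V\otimes R$. For any object $Z$, morphisms $V\otimes L\to Z$ correspond bijectively to $R$-linear maps $V\otimes R\to HF(L,Z)$. So $h_*$ comes from an automorphism $h$, and $g=\ev\circ h$.
\end{proof}

The triangle \eqref{eq:triangle} is thus isomorphic to one whose first map is $\ev$. This proves Theorem \ref{th:main}.

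For Corollary \ref{th:les}, take $Y=L_1$ and apply $HF(\tau_L(L_0),-)$. The evaluation map induces the Floer product
\[
HF(L,L_1)\otimes HF(\tau_L(L_0),L)\longrightarrow HF(\tau_L(L_0),L_1).
\]
The third term is $HF(\tau_L(L_0),\tau_L(L_1))\cong HF(L_0,L_1)$. By Proposition \ref{th:sphere}, $HF(\tau_L(L_0),L)$ is isomorphic to $HF(L_0,L)$, with a shift of degree by $n-1$. For potentials other than $w_L$, the claim follows from $\tau_L(L_0)\cong L_0$. \qed

\end{document}
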